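\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[all]{xy}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\def\C{{\mathbb C}}\def\P{{\mathbb P}}\def\Q{{\mathbb Q}}
\def\W{{\mathbb W}}\def\U{{\mathbb U}}
\def\O{{\mathcal O}}\def\E{{\mathcal E}}\def\I{{\mathcal I}}
\def\cQ{{\mathcal Q}}\def\cM{{\mathcal M}}\def\cT{{\mathcal T}}
\def\cC{{\mathcal C}}\def\cR{{\mathcal R}}\def\cL{{\mathcal L}}
\def\ep{\varepsilon}\def\hZ{\widehat Z}\def\mult{\operatorname{mult}}

\title[The general intersection of three quadrics]{The Classification of Mori Fibre Spaces Birational to a General Intersection of Three Quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

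\begin{abstract}
We determine all Mori fibre spaces birational to a general complete intersection $V$ of three quadrics in $\P^6$. Up to square birational equivalence there are exactly two: $V$ itself, and the classical conic bundle with discriminant of degree seven. In particular, $V$ is birational to no other Fano threefold of Picard number one with $\Q$-factorial terminal singularities, and to no Mori del Pezzo fibration. We list the Sarkisov links that can occur, with no restriction on their singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper starts from a remark in Section 1.1 of \cite{CM13}. Cutrone and Marshburn explain there that their tables of Sarkisov links with a smooth weak Fano centre serve a larger goal, the description of all birational maps between Fano threefolds. To reach that goal for a given threefold, two more things are needed. The centre must be allowed arbitrary terminal singularities, so that weighted blowups, singular curves and flips enter. The links must also be followed from every new model, including the infinitely many models of a fibration. We do both for the general intersection of three quadrics, the first member of Fano's series $V_{2g-2}$ that is not birationally rigid.

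Mori fibre spaces are always projective, $\Q$-factorial and terminal, and the ground field is $\C$. Two of them are \textit{square birational} if some birational map between them covers a birational map of the bases and is an isomorphism on generic fibres.

Let $V\subset\P^6$ be a general intersection of three quadrics, and let $\ell=\{y_0=\dots=y_4=0\}$ be a line on it. Write the quadrics as $ua_i(y)+vb_i(y)+q_i(y)$. Then $V$ is birational to the standard conic bundle
\begin{equation}\label{Xl}
X_\ell=\Big\{\sum x_ia_i=\sum x_ib_i=\sum x_iq_i=0\Big\}\subset\P^2\times\P^4,\qquad X_\ell\to\P^2 .
\end{equation}
Our main result says that there are no other models.

\begin{theorem}\label{main}
Let $V\subset \P^6$ be a general complete intersection of three quadrics. Every Mori fibre space birational to $V$ is either isomorphic to $V$ or square birational to $X_\ell\to\P^2$. Every Sarkisov link starting from one of these appears in Tables 1 and 2 of Section \ref{Tables}.
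\end{theorem}

Here ``general'' refers to a nonempty Zariski open set. Running a relative minimal model program gives the following consequence.

\begin{corollary}
Up to birational self-maps, $V$ has exactly one rational fibration in rational curves. Every rational fibration of $V$ in rational surfaces factors through such a fibration.
\end{corollary}

\begin{remark}
Of the six types of link from $V$ in Table 1, only those centred on lines and conics begin with a weak Fano blowup. The other four begin with antiflips. The tables are exhaustive, but we do not claim that every centre of a listed type starts a link.
\end{remark}

\subsection{Notations and Assumptions}
Write $\P^6$ as the space of lines in $\W=\C^7$, and let $Q_x$, $x\in\P^2$, be the net of quadrics through $V$. Let $\Delta\subset\P^2$ be its discriminant, $H$ the hyperplane class, and $T_p\subset\P^6$ the tangent space at $p\in V$. We assume:
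\begin{enumerate}
\item[(i)] $\Delta$ is a smooth septic;
\item[(ii)] every line on $V$ has normal bundle $\O\oplus\O(-1)$;
\item[(iii)] no quadric of the net contains a tangent space $T_p$;
\item[(iv)] for every hyperplane $\W_6\subset\W$ and all affine linear coordinates $(u,v)$ centred at a point of $\Delta$, the sextic $\det(Q_x|_{\W_6})$ contains a monomial $u^iv^j$ with $2i+j<6$;
\item[(v)] $V$ satisfies the conclusion of Proposition \ref{bound} below.
\end{enumerate}
It is well known that (i) and (ii) hold for general $V$. The failure of (iii) at a given point of $V$ has codimension four, so (iii) also holds in general.

\begin{lemma}
A general $V$ satisfies {\rm(iv)}.
\end{lemma}
\begin{proof}
The hyperplane, the point and the line $u=0$ depend on nine parameters. We fix them and find ten conditions on a net $Q_0+uQ_1+vQ_2$ that satisfies (i) and violates (iv).

The vertex $\nu$ of $Q_0$ must lie in $\W_6$. Since $uQ_1(\nu)+vQ_2(\nu)\ne0$ and the sextic has no linear term, $Q_0|_{\W_6}$ has corank two (three conditions). Since there is no quadratic term, the restrictions of $Q_1,Q_2$ to its kernel have a common null vector $z$ (three conditions).

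Identify a complement of $\langle\nu,z\rangle$ in $\W_6$ with its dual by $Q_0$, and let $w_i,r_i$ be the restrictions to it of $Q_i(z,\cdot)$, $Q_i(\nu,\cdot)$. The vectors $w_1,w_2$ are independent because $V$ is smooth at $z$. Up to a common factor, the cubic term of the sextic is
$$-(uQ_1(\nu)+vQ_2(\nu))(uw_1+vw_2)^2 .$$
It is a multiple of $u^3$, so $w_2^2=w_1w_2=Q_2(\nu)w_1^2=0$ (three conditions). The coefficient of $v^4$ is now $Q_2(\nu)Q_2(w_2)-(w_2r_2)^2$, which gives a tenth condition.
\end{proof}

We recall some facts from \cite{Be77}. Any net with smooth discriminant defines a smooth threefold and a theta characteristic on $\Delta$,
\begin{equation}\label{theta}
0\to\W\otimes\O(-2)\xrightarrow{\ Q\ }\W^*\otimes\O(-1)\to\theta\to0,\qquad H^0(\theta)=H^1(\theta)=0.
\end{equation}
The pair $(\Delta,\theta)$ determines the net. The generic quadric is the sum of two hyperbolic planes and a ternary form. The Brauer class $\alpha$ of the resulting conic is ramified exactly along $\Delta$, and its residue is the \'etale double cover given by $\theta(-2)$. The intermediate Jacobian $J(V)$ has dimension $14$, is indecomposable, and is not the Jacobian of a curve. In particular $V$ is irrational.

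Every surface in $V$ has degree divisible by $8$, and every hyperplane section is integral with isolated singularities. By (ii) the scheme of lines through a point $p$ is reduced. By (iii) it is cut out by three independent conics, so it has at most three points.

By \cite{Co95} (see also \cite{BLZ21}), a birational map between threefold Mori fibre spaces is a composition of Sarkisov links. Each link is defined over a surface, a curve or a point. A link over a point has the form
\begin{equation}\label{link}
\xymatrix{X\ar@{-->}[r]\ar[d]&Z&X^+\ar@{-->}[l]\ar[d]\\ Y&&Y^+}
\end{equation}
Here $\rho(X)=2$, the horizontal maps are isomorphisms in codimension one, and the vertical maps are extremal contractions, divisorial or of fibre type. They correspond to the two boundary rays of the movable cone. The class $A=-K$ lies in the interior of that cone, and the anticanonical model $Z$ is a terminal Fano threefold. We put $h=h^0(A)$. We call the link an \textit{involution} if an automorphism of $Z$ exchanges the two rays. Its two ends are then isomorphic.

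\subsection{History}
Birational rigidity was proved for the quartic by Iskovskikh and Manin \cite{IM71}, for the sextic double solid and the double quadric by Iskovskikh \cite{Isk79}, and for the general intersection of a quadric and a cubic by Iskovskikh and Pukhlikov \cite{IP96}. Among non-rigid threefolds, the results closest to ours are those of Grinenko on the double Veronese cone \cite{Gr04} and of Corti and Mella on a singular quartic \cite{CoM04}.

For three quadrics, Beauville proved irrationality \cite{Be77}, and the Torelli theorem is due to Friedman--Smith and Debarre \cite{FS86,De89}. To our knowledge the Mori fibre spaces had not been determined. Sarkisov's rigidity theorem \cite{Sar80} applies to plane discriminants only from degree $12$ on. The classification begun in \cite{CM13}, and continued most recently in \cite{CM26}, assumes that $X$ in (\ref{link}) is smooth with $-K_X$ nef.

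Our proof replaces that assumption by a count of moduli. For quasismooth Fano threefolds with a K3 anticanonical section, the count is a formula of Brown and Fatighenti \cite{BF17}. To allow all terminal singularities we use the methods of Steenbrink, Namikawa, Sano, Friedman and Laza \cite{St85,St97,NS95,Sa16,FL22}. The involutions are of the kind used in \cite{CPR00}. The skew form on cohomology in Section \ref{eqs} is a known tool for symmetric resolutions; see \cite{Ku24}.

\section{The Central Threefold}
\subsection{Equations and Bounds}
Let $Z$ be a terminal Fano threefold, not necessarily $\Q$-factorial. By \cite{Ka88} it has a small modification $\hZ\to Z$, possibly not projective, whose singularities are terminal and analytically $\Q$-factorial. Summing over the points $\frac1r(1,-1,b)$ in the basket of $\hZ$, put
$$\sigma=\sum(r-1),\qquad \beta=\sum\frac{b(r-b)}r\le\frac\sigma2 .$$
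A point that contributes only one element to the basket is a cyclic quotient. Reid's formula \cite{Re87}, with bars denoting residues modulo $r$, reads
\begin{equation}\label{RR}
h^0(mA)=\frac{m(m+1)(2m+1)}{12}A^3+2m+1-\sum\sum_{j=1}^m\frac{\overline{jb}\,(r-\overline{jb})}{2r}.
\end{equation}
In particular
\begin{equation}\label{degree}
0<A^3=2h-6+\beta .
\end{equation}

For a normal projective threefold $Y$, choose a smooth open set $Y^\circ$ whose complement has codimension at least two, and put
$$\ep(Y)=\sum_j(-1)^j\dim\operatorname{Gr}^1_FH^{j+1}(Y^\circ,\C).$$
By the Gysin sequence this does not depend on $Y^\circ$, and deleting a prime divisor from $Y^\circ$ adds $\chi(\O)$ of a smooth projective model of that divisor. For smooth rationally connected $Y$ we have $\ep=h^{1,2}-\rho$. Thus $\ep(V)=13$ and $\ep(X_\ell)=12$.

\begin{proposition}\label{bound}
For general $V$, every terminal Fano threefold $Z$ birational to $V$ satisfies
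$$h+\sigma\le\ep(Z)-6 .$$
If equality holds, every point of index two on $\hZ$ is a cyclic quotient.
\end{proposition}

We need two lemmas. Let $P\in\hZ$ have index $r$, and let $U=\{f=0\}\subset\C^4$ be its index one cover. Take an equivariant resolution $Y\to U$ with simple normal crossing exceptional divisor $D$, and put $\cQ=H^1(Y,\Omega^1(\log D))$. Number the characters of $\mu_r$ so that a generator of $\omega_U$ has weight one. Let $n_i(P)$ be the dimension of the weight $i$ part of $\cQ^*$.

\begin{lemma}\label{local}
We have $H^2(Y,\Omega^1(\log D))=0$ and $n_0(P)\le n_1(P)$. The inequality is strict if $r=2$ and $P$ is not a cyclic quotient.
\end{lemma}
\begin{proof}
We may assume that $U$ is singular. Let $\Omega_f=\Omega^4_{\C^4}/df\wedge\Omega^3_{\C^4}$, and put
$$\cM=f^{-2}\otimes\Omega_f,\qquad \cT=\cM/f\cM=H^1(U\setminus0,\Omega^2),\qquad B^p=H^1(Y,\Omega^p(\log D)(-D)).$$
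There are equivariant exact sequences
\begin{gather*}
0\to B^2\to\cT\to\cQ^*\to0,\\
0\to\omega_U/d\Omega_U^{[2]}\to B^1\to B^2\to0,\qquad
0\to B^1\to\cQ\to H^2(\partial U)\to0 .
\end{gather*}
The first is \cite[Theorem 2.1]{FL22} combined with local duality. The second comes from the spectral sequence of $\Omega^\bullet(\log D)(-D)$, which converges to zero \cite{NS95,St97}. Its terms with $q>0$ vanish for $p=0$ and for $p+q>3$, and its terms with $q=0<p$ are the reflexive forms. This also gives $H^2(\Omega^1(\log D)(-D))=0$. Now restrict $\Omega^1(\log D)$ to $D$. The cohomology of the restriction is $\operatorname{Gr}_F^1$ of that of the link $\partial U$, for which $H^1=0$, $H^2$ has type $(1,1)$ and $H^3$ has type $(2,2)$. This gives the third sequence and the stated vanishing.

Next we compute $\omega_U/d\Omega^{[2]}_U$. Let $H''=\Omega^4/df\wedge d\Omega^2$ be the Brieskorn lattice, and let $H_0\subset H''$ consist of the $\psi$ with $f\psi=df\wedge\eta$ for some $\eta$. The elements of $\Omega_U^{[2]}$ are the residues of these $\eta/f$, and $f\,d(\eta/f)=d\eta-\psi=t\partial_t\psi$. Hence
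$$\omega_U/d\Omega_U^{[2]}=f^{-1}\otimes H''/t\partial_tH_0 .$$
Since $U$ is a rational singularity, $H''$ has finite colength in the step $V^{>0}$ of the $V$-filtration, on which $t\partial_t$ is an equivariant automorphism. So $H''/t\partial_tH_0$ has the same character as $H''/H_0=f^{-1}\otimes f\Omega_f$. Thus $[B^1]-[B^2]=[\cM]-[\cT]$, and
$$[\cQ]+[\cQ^*]=[\cM]+[H^2(\partial U)].$$
The last term has no invariants, because $P$ is analytically $\Q$-factorial. If $m_i$ is the dimension of the weight $i$ part of $\cM$, we get
\begin{equation}\label{chars}
2n_0=m_0,\qquad n_1+n_{-1}\ge m_1 .
\end{equation}

The Koszul complex of the partial derivatives computes the trace of $g\ne1$ on the Milnor algebra as a product over the coordinates. A coordinate $w$ moved by $g$ contributes $(1-\chi_{\partial_wf}(g))/(1-\chi_w(g))$, where $\chi$ denotes the character. A fixed coordinate, on whose axis $f$ has order $k$, contributes $k-1$. We now use Mori's list \cite{Mo85,Re87} and the fact that $\cQ^*$ is a quotient of the cyclic module $\cT$. There is nothing to prove if $r=1$.

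\textit{Index two}: Three coordinates are odd, and $f$ has order $k\ge2$ on the fourth axis. Then $m_1=m_0+k-1$, so $n_1>n_0$ by (\ref{chars}).

\textit{Type $cA/r$}: Here $f=xy+g(z^r,t)$ with weights $(a,-a,1,0)$. Multiplication by $z^{r-1}$ maps the weight one part of $\cQ^*$ onto the weight zero part.

\textit{Type $cD/3$}: Here $f=u^2+x^3+c(y,z)+\cdots$ with weights $(0,2,1,1)$ on $(u,x,y,z)$, where $c$ is a nonzero cubic. We may assume that $c$ contains $y^3$. The trace formula gives $m_1=m_0+1$. The Milnor algebra modulo $z$ is spanned by $1,x,y,xy$, so multiplication by $z$ shows that $n_{-1}\le n_1+1$. Apply (\ref{chars}).

\textit{Type $cAx/4$}: Here $f=x^2+y^2+g(z^2,t)$ with weights $(1,3,1,2)$, and $g(0,t)$ has odd order $2k+1$. A generator has trace $0$ and its square has trace $2k$, so $m_1=m_0+k$. Modulo $z^2$ we have $t^{2k}=0$ in the Milnor algebra, so multiplication by $z^2$ shows that $n_{-1}\le n_1+k$. Apply (\ref{chars}) again.
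\end{proof}

\begin{lemma}\label{euler}
On $\hZ$, with reflexive tensor products,
$\chi(\Omega^{[1]}\otimes K)-\chi(\Omega^{[1]})=21-h-\sigma$.
\end{lemma}
\begin{proof}
The expression $\chi(\Omega^{[1]}\otimes K)-\chi(\Omega^{[1]})+\chi(-K)-21\chi(\O)$ vanishes on a smooth compact threefold by Riemann--Roch. On a terminal threefold, comparison with a resolution shows that it is a sum of terms depending only on the singular germs. On an index one cover, the four sheaves remain flat when $f$ is deformed. By Reid's argument \cite[\S9]{Re87}, each germ therefore contributes as much as its basket. For $\frac1r(a,-a,1)$ the Lefschetz formula gives
$$\frac1r\sum_{\zeta\ne1}\frac{(\zeta^a+\zeta^{-a}+\zeta)(\zeta-1)+\zeta^{-1}-21}{(1-\zeta^a)(1-\zeta^{-a})(1-\zeta)}
=\frac1r\sum_{\zeta\ne1}\Big(1-\frac{12}{|1-\zeta^a|^2}\Big)=1-r.$$
Finally $\chi(-K)=h$ and $\chi(\O)=1$ by vanishing.
\end{proof}

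\begin{proof}[Proof of Proposition \ref{bound}]
Let $Z'\to Z$ be the $\mu_m$-cover defined by a smooth member of $|mA|$ that avoids the singular points. Over those points it is the index one cover, so the pullback $A'$ of $A$ is an ample line bundle. Take an equivariant projective resolution $Y\to Z'$ that is an isomorphism over $Z_{\rm reg}$, with simple normal crossing complement $D$. Put
$$\mathcal F=\Omega_Y^2(\log D)(-D)\otimes A',\qquad \nu(Z)=\dim H^1(Y,\mathcal F)^{\mu_m}.$$
Since $K_Y+A'$ is effective, $T_Y(-\log D)\subset\mathcal F$. So in any family where these choices can be made simultaneously, the Kodaira--Spencer map to $\operatorname{Ext}^1(\Omega_Z,\O_Z)=H^1(Z_{\rm reg},T_Z)$ factors through $H^1(\mathcal F)^{\mu_m}$.

Terminal Fano threefolds form a bounded family \cite{Bi21}. Divide its base into finitely many smooth strata on which, after a base change, the choices are simultaneous and $\nu$ and $h^0(T_Z)$ are constant. On a stratum with $h^0(T_Z)=0$ and $\nu\le26$, the fibres have at most $26$ moduli. The $14$-dimensional principally polarized factors of the intermediate Jacobians of their resolutions then form a constructible set of dimension at most $26$. The $J(V)$ have $27$ moduli \cite{FS86}, so we may take $J(V)$ outside these finitely many sets.

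Now let $Z$ be birational to $V$. Then $H^0(T_Z)=0$, since a rationally connected threefold with a nontrivial action of $\mathbb G_a$ or $\mathbb G_m$ is rational. By \cite{CG72}, $J(V)$ is a factor of the intermediate Jacobian of any resolution of $Z$. Hence $\nu(Z)\ge27$.

It remains to compute $\nu(Z)$. Steenbrink's theorem \cite{St85} says that $H^q(Y,\Omega^p(\log D)(-D)\otimes A')=0$ for $p+q>3$. Also $H^0(\mathcal F)^{\mu_m}\subset H^0(T_Z)=0$. By duality and Hodge theory,
$$\nu(Z)=\chi(\Omega^1_Y(\log D)\otimes A'^{-1})^{\mu_m},\qquad \ep(Z)=\chi(\Omega^1_Y(\log D))^{\mu_m}.$$
We may assume that $Y$ dominates the corresponding cover of $\hZ$, and push forward to it. The derived direct image of $\Omega^1(\log D)$ is unaffected by further blowups of points and curves: it is dual to the second Du Bois complex, which ignores such subsets. So Lemma \ref{local} describes its higher direct images, and
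$$\nu(Z)=\chi(\hZ,\Omega^{[1]}\otimes K)-\sum n_1(P),\qquad \ep(Z)=\chi(\hZ,\Omega^{[1]})-\sum n_0(P).$$
By Lemma \ref{euler},
$$27\le\nu(Z)=\ep(Z)+21-h-\sigma-\sum\big(n_1(P)-n_0(P)\big).$$
Both assertions follow from Lemma \ref{local}.
\end{proof}

Combining the proposition with (\ref{degree}) and $\beta\le\sigma/2$ gives:

\begin{corollary}\label{three}
If $Z$ is birational to $V$ and $\ep(Z)=12+g$, then $g>6-3h$. In particular $h\ge3$ when $g=0$.
\end{corollary}

\subsection{Numerical Checks}
Say that an exceptional divisor $G$ over a threefold $Y$ is \textit{non-terminal} for a linear system $\cL$ if $a(G;Y,S)\le0$ for every $S\in\cL$.

\begin{lemma}\label{count}
Suppose that $Y$ is smooth and that the base scheme $B$ of $\cL$ has dimension at most one and embedding dimension at most two everywhere. Then every non-terminal divisor is centred on a curve of $B$. The number centred on a given curve is at most the length of $B$ at its generic point.
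\end{lemma}
\begin{proof}
At each point of $B$ some member $S=\{s=0\}$ is smooth. The exceptional divisors with $a(G;Y,S)\le0$ are the divisors $G_k$ obtained by blowing up a curve of $S$ and then its copies on the strict transforms of $S$, $k$ times in all. At the generic point of this curve the base ideal is $(s,t^n)$. The divisor $G_k$ has discrepancy $k$ over $Y$ and order $\min(k,n)$ on this ideal. So it is non-terminal only if $k\le n$.
\end{proof}

For a link (\ref{link}), let $\delta$ be the number of exceptional divisors $G$ over $Z$ with $a(G;Z)<1$. If all non-Gorenstein points of $\hZ$ are cyclic quotients, then $\delta=\sigma$. For $S\in|mA|$ we have
$$a(G;X,S/m)=a(G;Z,S/m)\le a(G;Z),$$
and the left side is an integer when $m=1$. So \textit{each divisor counted by $\delta$ is non-terminal for $|A|$ on $X$. If $X$ is smooth, its centre lies in the base locus of every $|mA|$.}

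\begin{lemma}\label{double}
If $Z$ is a finite double cover of a weighted projective space, the link is an involution.
\end{lemma}
\begin{proof}
The covering involution fixes only the line $\Q A$ in $\operatorname{Cl}(Z)\otimes\Q$. It therefore exchanges the two rays of the movable cone.
\end{proof}

\begin{proposition}\label{criterion}
Consider a link {\rm(\ref{link})} with $X$ birational to $V$. Suppose that $\ep(X)=12$, $h=3$, $\delta\le2$, and every member of $|A|$ is a prime divisor. Suppose that the general fibre of the map $y:X\dashrightarrow\P^2$ given by $|A|$ is irreducible or has rational components. Then the link is an involution.
\end{proposition}
\begin{proof}
Proposition \ref{bound} gives $\sigma\le3$. If $\sigma=3$, it also shows that all non-Gorenstein points of $\hZ$ are cyclic quotients, and then $\delta=3$. So $\sigma\le 2$, and by (\ref{degree}) the indices in the basket are $(2)$, $(3)$ or $(2,2)$. Put $k=4,3,2$ respectively. Then $A^3=2/k$, and (\ref{RR}) gives $h^0(kA)=16,11,7$. In each case some $w\in H^0(kA)$ is not a polynomial in $y_1,y_2,y_3$.

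Since all members of $|A|$ are prime, $y$ is dominant and contracts no divisor to a point. A general member of a covering family of rational curves has $A$-degree at least two on $Z$, while the fibres of $y$ have degree at most $A^3\le1$. So the general fibre is irreducible.

If $w$ were algebraic over $\C(y)$, it would thus lie in $\C(y)$. A nonconstant denominator would give it a pole on $X$, so it would be a polynomial. Hence $(y,w):Z\dashrightarrow\P(1,1,1,k)$ is dominant. Its degree is at most $kA^3=2$. Since $A$ is ample, equality holds only if the map is a finite morphism. The degree is not one because $V$ is irrational, so Lemma \ref{double} applies.
\end{proof}

\section{The Fano Case}
In this section the link (\ref{link}) starts with a divisorial extraction $X\to V$, with exceptional divisor $E$. If the centre is a curve of geometric genus $g$, then $\ep(X)=12+g$. If it is a point, then $X$ is a weighted blowup with weights $(1,a,b)$, where $a\le b$ are coprime \cite{Kk01}, and $\ep(X)=12$.

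\subsection{Elimination of Cases}
\begin{proposition}\label{points}
If the centre is a point $p$, then $X$ is its ordinary blowup, and $p$ lies on one, two or three lines of $V$.
\end{proposition}
\begin{proof}
By Corollary \ref{three}, three independent hyperplane sections have weighted order at least $a+b$. They have no linear terms, so they span the hyperplanes containing $T_p$. If $b>1$, then $2a<a+b$, and their quadratic terms are all divisible by the coordinate of weight $b$. Then $V$ contains a plane, which is impossible.

On the ordinary blowup, the base scheme of $|A|=|H-2E|$ is the disjoint union of the strict transforms of the lines through $p$. It is reduced by (ii). If it is empty, then $A$ is free and defines a map to $\P^2$, so $A$ is not big.
\end{proof}

\begin{proposition}\label{curves}
If the centre is a curve $C$, then $C$ is a line, a conic, or a twisted cubic with a secant or tangent line in $V$, and $X$ is its blowup.
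\end{proposition}
\begin{proof}
Since $A=H-E$ is interior to the movable cone, some mobile system $\cL\subset|nH|$ has $\mult_C\cL>n$. Intersecting two members gives $d=\deg C\le7$. Let $\Pi\cong\P^k$ be the span of $C$, so that $h=6-k$.

Suppose that $k\le3$. Then $V\cap\Pi$ is a curve cut out by quadrics. So $C$ is a line, a conic, a twisted cubic or a complete intersection of two quadrics in $\P^3$. It is a local complete intersection, so $X$ is its blowup. If $k=3$ and $V\cap\Pi=C$, then $A$ is free and not big. The remaining possibilities are those in the statement.

Suppose that $k\ge4$. Castelnuovo's bound gives $p_a(C)\le d-k\le3$. Corollary \ref{three} then gives $k=4$ and $g\ge1$, so $d\ge4+g\ge5$. The hyperplanes through $\Pi$ cut a pencil on $V$ with base curve $B=C+R$, where $\deg R=8-d$.

Call $p$ \textit{bad} if $B$ has embedding dimension three there, that is, if all members of the pencil are singular at $p$. At a bad point
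$$4\le\mult_pB\le(1+p_a(C)-g)+(8-d)\le5-g .$$
So $g=1$, all components of $R$ are lines through $p$, and the tangent cones form a pencil of conics with no fixed component.

There is at most one bad point. Two of them would lie on a line $\ell\subset R$. The sections of $N^*_{\ell/V}(1)=\O(1)\oplus\O(2)$ vanishing at two given points form a space of dimension one. Some member of the pencil would then be singular along $\ell$, which is impossible.

\textit{Case $g=1$}: We have $\sigma\le5$ and $\beta>2$. So $\sigma=5$ and the basket has indices $(2,2,2,2,2)$ or $(2,2,2,3)$. Equality holds in Proposition \ref{bound}, so $\delta=5$. Together with $E$, this gives six divisors over $V$ that are non-terminal for the pencil.

If there is no bad point, Lemma \ref{count} allows at most $1+\deg R\le4$. If $p$ is bad, blow it up; this is crepant for the pencil. The new base scheme has no curve in the exceptional plane. It also has embedding dimension at most two. Otherwise all conics of the pencil would be singular at one point. This would be their only base point, hence the direction of a line of $R$, and the scheme of lines through $p$ would not be reduced. So Lemma \ref{count} allows at most five non-terminal divisors over $V$, a contradiction.

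\textit{Case $g\ge2$}: There is no bad point, and $\deg R\le2$. Let $S$ be a general member of the pencil. If $R$ is reduced, then $S$ is a smooth K3 surface and $R$ is a line, a conic or two lines. If $R=2\ell$, then $S$ has at most two nodes on $\ell$, at the moving zeros of a section of $\O(1)\oplus\O(2)$, and $\ell^2\le-1$. In all cases the components of $R$ have a negative definite intersection form on $S$.

Restrict $\cL$ to $S$, where $H\sim C+R$. Since $\mult_C\cL>n$, some divisor $P$ supported on $R$ is equivalent to a nonzero effective divisor having no component in $R$. Then $P$ is nonnegative on each component of $R$, so $P\le0$. This contradicts $H\cdot P>0$.
\end{proof}

\subsection{Geometric Description of Cases}
\begin{proposition}\label{easy}
A link centred on a line $\ell$ ends in $X_\ell\to\P^2$, and a link over a point starting from $X_\ell$ ends in $V$. A link centred on a conic, on a twisted cubic, or on a point lying on one or two lines is an involution.
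\end{proposition}
\begin{proof}
The blowup of $\ell$ and the threefold $X_\ell$ both have free anticanonical systems, which map them birationally onto the quartic $\det(a_i,b_i,q_i)=0$. If their common anticanonical model is terminal, both maps are small. This proves the first sentence.

For a conic, $A$ is free with $A^3=2$ and $h=4$, so Lemma \ref{double} applies.

In the other cases we check Proposition \ref{criterion}. Lemma \ref{count} gives $\delta\le2$; for a twisted cubic, apply it on $V$ to the union of $C$ and its secant line. The members of $|A|$ are prime, because no hyperplane section is singular along a curve or, by (iii), has a triple point. The general fibre of $y$ has degree at most seven in $\P^6$. If it is reducible, its components have equal degree, at most three. They are then rational, since $V$ contains no plane cubic.
\end{proof}

Now let $p$ lie on three lines. By (iii), in suitable coordinates $(u_0,\dots,u_3,y_1,y_2,y_3)$ the net is
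\begin{equation}\label{net}
Q_x=u_0(x\cdot y)+x_1u_2u_3+x_2u_1u_3+x_3u_1u_2+\sum_{i=1}^3u_il_i(x,y)+c(x,y),
\end{equation}
where the $l_i$ have bidegree $(1,1)$ and $c$ has bidegree $(1,2)$. Let $F=\{x\cdot y=0\}\subset\P^2_x\times\P^2_y$ and $F_i=F\cap\{x_i=0\}$. Put
\begin{gather}
b=4x_1x_2x_3c+\sum x_i^2l_i^2-2\sum_{i<j}x_ix_jl_il_j,\label{b}\\
c_1=x_2l_2-x_3l_3,\qquad c_2=x_3l_3-x_1l_1,\qquad c_3=x_1l_1-x_2l_2 .\label{c}
\end{gather}
Let $\overline T\to F$ be the double cover $t^2=b$. It contains the surfaces $\overline G_i=\{x_i=0,\ t=c_i\}$.

\begin{lemma}\label{flag}
\begin{enumerate}
\item For any net {\rm(\ref{net})}, the generic quadric is the sum of two hyperbolic planes and a ternary form that defines the generic fibre of $\overline T\to\P^2_x$.
\item Suppose that the net defines $V$. Let $T$ be obtained by blowing up $p$ and then the three lines, and let $G_i$ be the divisors over the lines. Then some birational map $T\dashrightarrow\overline T$ over $\P^2_y$ sends each $G_i$ to $\overline G_i$.
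\end{enumerate}
\end{lemma}
\begin{proof}
(1) Split off the hyperbolic plane containing $p$ and complete the square in $u_1,u_2,u_3$. What remains is a hyperbolic plane plus $(b-t^2)/(4x_1x_2x_3)$.

(2) The system $|-K_T|$ is free and defines an elliptic fibration $T\to\P^2_y$, on whose generic fibre the $G_i$ are rational points. This fibre is the base curve of the pencil of quadric surfaces
$$x_1u_2u_3+x_2u_1u_3+x_3u_1u_2+s\sum u_il_i+s^2c=0,\qquad x\cdot y=0,$$
whose discriminant is $b$. It meets $s=0$ in the coordinate points $e_i$, which are the $G_i$, and in a fourth point $o$. Send a point $z$ of the curve to the quadric containing the line $oz$, together with the ruling of that line. This is the classical isomorphism with the curve $t^2=b$.

Explicitly, if $v_1,v_2$ span a line on the quadric and $\det(v_1,\dots,v_4)=1$, then $t$ is the determinant of the polar pairings of $v_1,v_2$ with $v_3,v_4$. The quadric containing $oe_1$ has $x_1=0$ and contains $e_2e_3$ in its other ruling. For $e_2e_3$ we get $t=x_3l_3-x_2l_2$, so $oe_1$ has $t=c_1$. The other two points follow by cyclic symmetry.
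\end{proof}

\begin{proposition}\label{triple}
A link centred on a point lying on three lines ends in a conic bundle square birational to $X_\ell$.
\end{proposition}
\begin{proof}
Both $-K_T$ and $-K_{\overline T}$ are pulled back from $\O_{\P^2_y}(1)$. Let $\Omega$ and $\overline\Omega$ be the three-forms with poles over a general line. Their ratio $\overline\Omega/\Omega$ is a rational function on $\P^2_y$, independent of the line. On a prime divisor of the normalization of $\overline T$ not lying over the line, $\overline\Omega$ has order at most zero, and $\Omega$ has order at least zero since $T$ is smooth. So the ratio has no zeros and is constant.

A prime divisor of $\overline T$ that dominates $\P^2_x$ meets the smooth locus of $\overline T$. It therefore has discrepancy zero over $T$, so it is a divisor on $T$. It is not one of the $G_i$, so it is a divisor on $X$. Hence the sections on $X$ of all multiples of the mobile class $x^*\O(1)$ are constant on the generic conic. This class thus spans the second ray of the movable cone, and the link ends in the fibration $x$. By Lemma \ref{flag}(1) its generic fibre has class $\alpha$.
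\end{proof}

\section{The Conic Bundle Case}
In this section $\pi:X\to S$ is a Mori conic bundle square birational to $X_\ell$, and we identify $\C(S)$ with $\C(\P^2)$. The class $\alpha$ is unramified along every exceptional curve over $\P^2$. Indeed, since $\Delta$ is smooth, the residue at each successive blowup is a cover of $\P^1$ branched in at most one point. So the discriminant of $\pi$ is the strict transform $\Delta_S$ of $\Delta$.

\subsection{Elimination of Bases}
\begin{proposition}\label{relative}
A link from $X/S$ over a surface or a curve ends in a conic bundle square birational to $X/S$. Over a curve, it is the Geiser or Bertini involution attached to a pencil of lines in $\P^2$.
\end{proposition}
\begin{proof}
A link over a surface is an isomorphism on generic fibres. For a link over a curve, the fibres of $S$ over that curve form a pencil of rational plane curves, of degree $n$ and with multiplicities $m_i$ satisfying $\sum m_i=3n-2$. They meet $\Delta$ in at least $7n-\sum m_i=4n+2$ moving points. The generic fibre of $X$ over the curve is thus a del Pezzo surface of degree at most $6-4n$. So $n=1$ and the degree is one or two. The Bertini or Geiser involution exchanges its two extremal rays.
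\end{proof}

From now on the link is over a point, so $\rho(S)=1$. By \cite[Theorem 1.2.7]{MP08}, $S$ has Du Val singularities, so it is a del Pezzo surface.

We have $\ep(X)=\ep(X_\ell)=12$. Indeed, the two bundles agree over an open set, and their divisors over a common curve are birational. The curves that appear on only one base are rational, and there are equally many on each. By Corollary \ref{three},
$$h\ge3 .$$

Let $\E=\pi_*\O(A)$, a reflexive sheaf of rank three. Away from finitely many fibres, $X\subset\P(\E)$ is defined by a quadratic form $q$ on $\E^*$ with values in $\O(2K_S+\Delta_S)$. This form is anisotropic over $\C(S)$. Since $\pi$ has one-dimensional fibres and $A$ is $\pi$-ample, $q$ determines $X$. Adjunction gives
$$\Theta:=\pi_*(A^2)=-4K_S-\Delta_S,\qquad c_1(\E)=K_S+\Theta .$$

\begin{lemma}\label{sub}
\begin{enumerate}
\item If $\O(M)\subset\E$ has rank one, then $\Theta-2M$ is ample. In particular $\Theta$ is ample.
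\item If $\E'\subset\E$ is saturated of rank two, with quotient map $\varphi$, then $q(\varphi)$ is a nonzero section of $\Theta-2c_1(\E')$.
\end{enumerate}
\end{lemma}
\begin{proof}
The class $A-\pi^*M$ is effective, and $A-\pi^*M'$ is movable for a small ample $\Q$-divisor $M'$. Their product pushes forward to the effective class $\Theta-2M-2M'$. This proves (1). Part (2) follows from anisotropy.
\end{proof}

\begin{proposition}\label{base}
The map $\P^2\dashrightarrow S$ is an isomorphism, and $X\subset\P(\E)$ is a smooth standard conic bundle.
\end{proposition}
\begin{proof}
A general member of $|-K_S|$ is a plane curve of genus one and degree $n\ge3$, with $3n-\sum m_i=K_S^2$. Hence $-K_S\cdot\Delta_S\ge4n+K_S^2$, that is,
\begin{equation}\label{thetabound}
0<-K_S\cdot\Theta\le3K_S^2-4n .
\end{equation}
Equality holds only if $\Delta$ passes through all the base points. In particular $K_S^2\ge5$. By adjunction and the Hodge index theorem, a moving curve on $S$ then has anticanonical degree at least two.

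Take a three-dimensional space of sections of $\E$. There are three possibilities:
\begin{enumerate}
\item[(A)] it generates a subsheaf of rank three, so $K_S+\Theta$ is effective;
\item[(B)] it generates a subsheaf with saturation $\E'$ of rank two, and its second exterior power injects into $H^0(\det\E')$;
\item[(C)] two independent sections lie in a subsheaf $\O(M)$ of rank one.
\end{enumerate}
By Lemma \ref{sub}, $-K_S\cdot\Theta\ge4$ in every case. So $K_S^2\ge6$, and $S$ is $\P^2$, $\P(1,1,2)$ or $\P(1,2,3)$ by \cite{MZ88}. Since $-K_S$ is divisible by three in the first case and by two in the second, (\ref{thetabound}) gives $n=3,4,3$ respectively.

In the first case the map is an isomorphism. Then $\E$ is locally free and $q$ has smooth discriminant, so $X$ is standard. We exclude the other two cases.

For $\P(1,1,2)$, the map is given by the conics through two infinitely near points. For $\P(1,2,3)$, it is given by the cubics through three points, which must be infinitely near and collinear. So in coordinates $(u:v:z)$ the map is
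$$(u:v:uz)\qquad\text{or}\qquad(u:uv:u^2z).$$
By (\ref{thetabound}), $\Theta\le-K_S$. If equality holds, then $\Delta_S$ misses the singular point $o=(0:0:1)$ of $S$. In that case $\E$ is not locally free at $o$. Otherwise $\pi$ would be a smooth morphism near $o$, and $X$ would be singular along a curve.

\textit{Case} (A): We get $\Theta=-K_S$ and $\E=\O^3$, which was just excluded.

\textit{Case} (B): Since $h^0(\det\E')\ge3$, Lemma \ref{sub}(2) forces $\Theta=-K_S=2c_1(\E')$. Then $q(\varphi)$ is a nonzero constant, so $\E=\E'\oplus\O(-2)$ or $\E=\E'\oplus\O(-3)$ respectively. Thus $\E'$ is not locally free at $o$, and all wedge products of our sections vanish there. On $\P(1,2,3)$ this is impossible, since they span $H^0(\O(3))$. On $\P(1,1,2)$ they must span $u^2,uv,v^2$. Cramer's rule gives a basis with $u^2y_1+uvy_2+v^2y_3=0$. Then $y_3$ is divisible by $u$, so $\O(1)\subset\E$, and we are reduced to (C).

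\textit{Case} (C): We may take $M=\O(1)$ or $M=\O(2)$ respectively. The corresponding member of $|A-\pi^*M|$ is a bisection. So $\alpha$ is split by the square root of its discriminant $a\in H^0(-2K_S-2M)$. Modulo squares, $a$ is the plane sextic $a(u,v,uz)$ or the plane quartic $u^{-4}a(u,uv,u^2z)$.

Such a form does not vanish on $\Delta$, and its square root on $\Delta$ defines the residue of $\alpha$. For the quartic this square root is a section of $\theta$, contradicting (\ref{theta}). For the sextic it is a section of $\theta(1)$, that is, the equation of a hyperplane $\W_6\subset\W$. By (\ref{theta}) its square is the restriction of $\det(Q_x|_{\W_6})$, so this determinant is proportional to $a(u,v,uz)$.

All monomials $u^iv^j$ of $a(u,v,u)$ have $2i+j\ge6$. Moreover the point $u=v=0$ lies on $\Delta$, since otherwise $\Delta_S\in|\O(14)|$ and $\Theta=2M$, against Lemma \ref{sub}(1). This contradicts (iv).
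\end{proof}

\subsection{Equations over the Plane}\label{eqs}
Now $c_1(\E)=2$, and $q$ takes values in $\O(1)$. Its cokernel is determined by the residue of $\alpha$, so
\begin{equation}\label{res}
0\to\E^*(-2)\xrightarrow{\ q\ }\E(-1)\to\theta\to0 .
\end{equation}
A section of $\E^*(-1)$ would be isotropic. Hence $H^0(\E^*(-1))=0$, and (\ref{res}) gives $H^0(\E(-1))=0$. Since $\pi$ has no rational section, it follows that every member of $|A|$ is prime. Put
$$N=H^1(\E(-1))\cong H^1(\E^*(-2)),\qquad \U=H^1(\E(-2)).$$
Cup product and $q$ give a skew pairing on $\bigoplus_kH^1(\E^*(k))$ that is linear over the polynomial ring. On $N$ it is a form $\omega$, which is nondegenerate by Serre duality. Thus $\dim N$ is even, and
\begin{equation}\label{iso}
\textit{a cyclic graded submodule of } \textstyle\bigoplus_kH^1(\E^*(k)) \textit{ meets $N$ in an isotropic subspace.}
\end{equation}

Sequence (\ref{res}) gives a map $u\mapsto\bar u$ from $\U$ to $H^1(\theta(-1))=\W$. Up to sign, its transpose is the connecting map $\W^*=H^0(\theta(1))\to H^1(\E^*(-1))$. So its image $\overline\U$ is the annihilator of $H^0(\E)$, of dimension $7-h$.

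\begin{lemma}\label{identity}
Let $x,x'$ be linear forms defining a point $a\notin\Delta$. There is a constant $c\ne0$ such that $Q_a(\bar u)=c\,\omega(xu,x'u)$ for all $u\in\U$.
\end{lemma}
\begin{proof}
The Koszul sequence $0\to\theta(-1)\to\theta^{\oplus2}\to\theta(1)\to0$ of $x,x'$ is exact. By (\ref{theta}), its connecting map $\W^*\to\W$ is a nonzero multiple of $Q_a^{-1}$.

In \v Cech cochains write $xu=q(n)+\partial s$ and $x'u=q(n')+\partial s'$. Up to sign, the image of $xs'-x's$ is the section of $\theta(1)$ that is sent to $\bar u$. Its image in $H^1(\E^*(-1))$ is $x'n-xn'$. Its pairing with $\bar u$ is therefore $\pm(\langle n,x'u\rangle-\langle n',xu\rangle)=\pm2\omega(xu,x'u)$.
\end{proof}

\begin{proposition}\label{bundles}
The bundle $\E$ has one of the following forms:
\begin{enumerate}
\item[(a)] $0\to\O(-1)^2\to\O^5\to\E\to0$;
\item[(b)] $0\to\O^3\to\E\to\cC\to0$, where $\cC$ is the cokernel of an injective map $m:\O(-2)^2\to\O(-1)^2$ whose entries are not all proportional;
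\item[(c)] $0\to T_{\P^2}(-1)\to\E\to\I_\Xi(1)\to0$, where $\Xi$ consists of three distinct non-collinear points.
\end{enumerate}
\end{proposition}
\begin{proof}
If $N=0$, then $\E$ is $0$-regular and $\E(-1)$ is acyclic, so Beilinson's theorem gives (a). Assume that $\dim N=2k+2>0$. Since $H^0(\E(-1))=0$, the sections of $\E$ generate a subsheaf of rank three or two.

\textit{Rank three}: Three sections give $0\to\O^3\to\E\to\cC\to0$, and dually $0\to\E^*\to\O^3\to\cR\to0$. The sheaf $\cR$ is pure of dimension one and multiplicity two. We have $H^1(\E^*(-j))=H^0(\cR(-j))$ for $j\ge1$, and $H^1(\cR(-2))=0$.

A destabilizing subsheaf of $\cR$ would be a line bundle on a line. By (\ref{iso}) it would give an isotropic subspace of $N$ of dimension greater than $k+1$. So $\cR$ is semistable. Then $\cR(-3-k)$ has $\chi=0$ and no sections, so it is the cokernel of a map $\O(-2)^2\to\O(-1)^2$. Dually, $\cC$ is the cokernel of a map $m:\O(-2-k)^2\to\O(-1-k)^2$.

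Suppose that the entries of $m$ are all proportional, and let $\lambda$ be the line they define. Then $\E^*|_\lambda$ contains $\O_\lambda(1+k)^2$, which is isotropic for degree reasons. This gives $\lambda\subset\Delta$, a contradiction.

The module of twisted sections of $\cR$ has two generators $a_1,a_2$, with relations given by $m$. Multiplying these relations by $a_1$ and $a_2$ shows that all entries of $m$ kill $a_1\cup a_2$. They span at least two linear forms, so $\omega$ has rank at most two. Thus $k=0$, and (b) holds.

\textit{Rank two}: We have $0\to\E'\to\E\xrightarrow{\varphi}\I_\Xi(j)\to0$, where $\E'$ is locally free, $H^0(\E')=H^0(\E)$, and $\Xi$ is finite. The form $q(\varphi)$ is nonzero, has degree $1+2j$, and lies in $\I_\Xi^2$. So $j\ge0$. Also $c_1(\E')=2-j\ge1$, since $h\ge3$. Two sections give
$$0\to\O^2\to\E'\to\cC'\to0,$$
where $\cC'$ is pure of multiplicity $2-j$ and has a nonzero section.

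Suppose that $j=0$. Then $\Xi$ is empty. The section $1$ of $\O$ does not lift to $\E$, so $H^1(\cC')\ne0$. Hence a section of $\cC'$ cannot generate the structure sheaf of a conic, and must generate that of a line. Let $\O_\lambda(c)$ be the quotient of $\cC'$ by the saturation of this subsheaf. Then $N=H^1(\cC'(-1))$ injects into $H^1(\O_\lambda(c-1))$, so the equation of the line $\lambda$ acts as zero from $\U$ to $N$. Moreover $c\le-2$, and $H^0(\cC'(-1))=0$, so $h=3$. By Lemma \ref{identity}, the quadrics $Q_a$ with $a\in\lambda$ all vanish on the four-dimensional space $\overline\U$. Then $V$ contains a surface of degree at most two, a contradiction.

So $j=1$. Since $H^0(\E'(-1))=0$, the sheaf $\cC'$ is the structure sheaf of a line. Thus $\E'=T_{\P^2}(-1)$ and $h=3$. It follows that $\Xi$ lies on no line and that $N=H^1(\I_\Xi)$. The length $e$ of $\Xi$ is odd, because $\dim N=e-1$. The scheme $\Xi$ is curvilinear, because a cubic lies in $\I_\Xi^2$.

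We claim that $e=3$. If a line $\lambda$ meets $\Xi$ in length $n$, then $N$ surjects onto $H^1(\O_\lambda(-n))$. Dualizing and using (\ref{iso}) gives
$$2(n-1)\le e-1 .$$
If the cubic $q(\varphi)$ is reduced, its partial derivatives give $e\le4$. If it is $\lambda^2\lambda'$ with $\lambda'\neq\lambda$, they give $n\ge e-1$. If it is $\lambda^3$, restriction to smooth branches containing $\Xi$ gives $3n\ge2e$. In each case $e=3$.

It remains to show that $\Xi$ is reduced. Put $R=H^0(\O_\Xi)$, which we identify with the space of linear forms. Then $N=R/\C$, and
$$0\to H^1(T_{\P^2}(-3))=\C u_0\to\U\to R\to0 .$$
Thus $\U\cong\overline\U$, and all linear forms kill $u_0$. By Lemma \ref{identity}, $V$ meets the corresponding $\P^3$ in a cone with vertex $u_0$. Its base is the scheme of those $u\in R$, up to scalars, for which multiplication $u:R\to R/\C$ has rank at most one.

This scheme is finite, since $V$ has no surface in a $\P^3$. So it has length three, and it is reduced by (ii). Each of its points is a non-unit of $R$, and hence spans a one-dimensional ideal. A curvilinear algebra has exactly one such ideal for each point of its support. So $\Xi$ has three points, and (c) holds.
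\end{proof}

\subsection{Geometric Description of Cases}
\begin{proposition}\label{ends}
In cases {\rm(a)} and {\rm(c)} the link ends in $V$. In case {\rm(b)} it is an involution.
\end{proposition}
\begin{proof}
Let $L=\pi^*\O(1)$.

\textit{Case} (a): The resolution of $\operatorname{Sym}^2\E$ shows that $q$ lifts to $\operatorname{Sym}^2(\O^5)(1)$. So $X$ has equations of the form (\ref{Xl}). The net $ua_i+vb_i+q_i$ has the same discriminant and Brauer class as $q$, so it defines $V$. Apply Proposition \ref{easy}.

\textit{Case} (b): We check Proposition \ref{criterion}. The general fibre of $y$ maps birationally onto a plane curve of degree at most $A^2L=5$. If it is reducible, its components are therefore rational.

The base scheme of $|A|$ is contained in $\P(\cC)$. This is a curve of $L$-degree two, cut out in $\P^2\times\P^1$ by two equations $m(x)z=0$ (we transpose $m$). It has embedding dimension at most two, because $m(\cdot)z\ne0$ for every $z\neq0$. By Lemma \ref{count}, at most two of the divisors counted by $\delta$ have a centre not contained in a fibre of $\pi$.

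The curve $\P(\cC)$ has a component in a fibre only if $m$ vanishes at a point, say $m=x_1M_1+x_2M_2$. The generators $y_i\in H^0(\E)$ and $z_j\in H^0(\E(1))$ then satisfy relations
$$x_1\xi_1+x_2\xi_2+x_3^2\xi_3=0,$$
where the $\xi_i$ are vectors of length two and $\xi_i\equiv M_iz$ modulo $y$ for $i=1,2$. By Cramer's rule, $\det(\xi_1,\xi_2)/x_3^2$ is a regular section of $2A$. On the component in question it equals $\det(M_1z,M_2z)$. This is not identically zero, since $\det m\ne0$ and $M_1,M_2$ are not proportional. So that component is not in the base locus of $|2A|$, and $\delta\le2$.

\textit{Case} (c): Take $\Xi$ to be the coordinate points. In $\P(\E)$ the base scheme of $|A|$ is $\P(\I_\Xi(1))$, the blowup of $\Xi$ in $\P^2$. The threefold $X$ cuts on it the unique cubic singular along $\Xi$. So the base scheme on $X$ consists of three disjoint smooth curves lying over the lines $x_i=0$. Let $T'\to X$ be their blowup, with exceptional divisors $G_i'$.

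The system $|-K_{T'}|$ is free, and the Euler relation gives a morphism $T'\to F$ of degree two. Each $G_i'$ maps isomorphically onto $F_i$, since both are the projectivization of $T_{\P^2}(-1)$ restricted to the line. The Stein factorization is a double cover $t^2=b$, where $b$ has bidegree $(4,2)$ by adjunction. The image of $G_i'$ is $\{x_i=0,\ t=c_i\}$ for some $c_i\in H^0(F_i,\O(2,1))$.

On the line $F_i\cap F_j$ we have $c_i=\pm c_j$. If $c_i=c_j\ne0$ there, the images of $G'_i$ and $G_j'$ meet at a smooth point of the double cover. The crepant map from $T'$ is an isomorphism over that point, while $G'_i$ and $G'_j$ are disjoint. Therefore $c_i=-c_j$ on $F_i\cap F_j$.

It follows that the $c_i$ have the form (\ref{c}). Indeed, terms $l_i=x_i\lambda_i(y)$ with $\lambda_i$ linear account for their values on the three lines. After subtracting these, $c_1=x_2x_3\lambda(y)$. The term $l_2=x_3\lambda(y)$ accounts for this without changing $c_2|_{F_2}$ or $c_3|_{F_3}$, and similarly for the other indices. The two sides of (\ref{b}) now agree on each $F_i$, so (\ref{b}) holds for a suitable $c$.

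Consider the resulting net (\ref{net}). By Lemma \ref{flag}(1) its Brauer class is $\alpha$. So its discriminant is $\Delta$, its theta characteristic is $\theta$, and it defines $V$. Lemma \ref{flag}(2) gives a birational map $T\dashrightarrow T'$ over $\P^2_y$ that sends $G_i$ to $G_i'$. Both threefolds are minimal models over $\P^2_y$, so this map is an isomorphism in codimension one. Hence $X$ is isomorphic in codimension one to the blowup of $p\in V$, and the link ends in $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the class consisting of $V$ and the Mori conic bundles square birational to $X_\ell$. By Propositions \ref{points}, \ref{curves}, \ref{easy} and \ref{triple}, every link from $V$ appears in Table 1 and ends in this class. By Propositions \ref{relative}, \ref{base}, \ref{bundles} and \ref{ends}, every link from one of the conic bundles appears in Table 2 and ends in this class. Every Mori fibre space birational to $V$ is joined to $V$ by a chain of links, so it belongs to the class.
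\end{proof}

\section{Tables}\label{Tables}
In both tables, ``conic bundle'' means one that is square birational to $X_\ell$. Nos.\ 10 and 12 are the inverses of Nos.\ 1 and 6.

\begin{table}[h]
\caption{Links from $V$}
\begin{tabular}{|c|l|c|l|c|}\hline
\textit{No.}&Centre&$h$&Other end&Ref\\ \hline\hline
1&line&5&conic bundle&\ref{easy}\\ \hline
2&conic&4&$V$&\ref{easy}\\ \hline
3&twisted cubic with a secant or tangent line in $V$&3&$V$&\ref{easy}\\ \hline
4&point on one line&3&$V$&\ref{easy}\\ \hline
5&point on two lines&3&$V$&\ref{easy}\\ \hline
6&point on three lines&3&conic bundle&\ref{triple}\\ \hline
\end{tabular}
\end{table}

\begin{table}[h]
\caption{Links from the conic bundles}
\begin{tabular}{|c|c|l|l|c|}\hline
\textit{No.}&Over a&Description&Other end&Ref\\ \hline\hline
7&surface&square birational map&conic bundle&\ref{relative}\\ \hline
8&curve&lines through a point of $\Delta$ (Geiser)&conic bundle&\ref{relative}\\ \hline
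9&curve&lines through a point off $\Delta$ (Bertini)&conic bundle&\ref{relative}\\ \hline
10&point&$\E$ of type (a)&$V$&\ref{ends}\\ \hline
11&point&$\E$ of type (b)&conic bundle&\ref{ends}\\ \hline
12&point&$\E$ of type (c)&$V$&\ref{ends}\\ \hline
\end{tabular}
\end{table}

\clearpage
\begin{thebibliography}{CoM04}
\bibitem[Be77]{Be77} A. Beauville. Vari\'et\'es de Prym et jacobiennes interm\'ediaires. Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 309--391.
\bibitem[Bi21]{Bi21} C. Birkar. Singularities of linear systems and boundedness of Fano varieties. Ann. of Math. 193 (2021), 347--405.
\bibitem[BLZ21]{BLZ21} J. Blanc, S. Lamy, S. Zimmermann. Quotients of higher-dimensional Cremona groups. Acta Math. 226 (2021), 211--318.
\bibitem[BF17]{BF17} G. Brown, E. Fatighenti. Hodge numbers and deformations of Fano 3-folds. arXiv:1707.00653.
\bibitem[CG72]{CG72} C.H. Clemens, P. Griffiths. The intermediate Jacobian of the cubic threefold. Ann. of Math. 95 (1972), 281--356.
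\bibitem[Co95]{Co95} A. Corti. Factoring birational maps of threefolds after Sarkisov. J. Algebraic Geom. 4 (1995), 223--254.
\bibitem[CoM04]{CoM04} A. Corti, M. Mella. Birational geometry of terminal quartic 3-folds I. Amer. J. Math. 126 (2004), 739--761.
\bibitem[CPR00]{CPR00} A. Corti, A. Pukhlikov, M. Reid. Fano 3-fold hypersurfaces. In Explicit birational geometry of 3-folds, Cambridge Univ. Press (2000), 175--258.
\bibitem[CM13]{CM13} J. Cutrone, N. Marshburn. Towards the classification of weak Fano threefolds with $\rho=2$. Cent. Eur. J. Math. 11 (2013), 1552--1576.
\bibitem[CM26]{CM26} J. Cutrone, N. Marshburn. A Sarkisov involution from a rational cubic curve on a quartic double solid. arXiv:2610.26364.
\bibitem[De89]{De89} O. Debarre. Le th\'eor\`eme de Torelli pour les intersections de trois quadriques. Invent. Math. 95 (1989), 507--528.
\bibitem[FL22]{FL22} R. Friedman, R. Laza. Deformations of singular Fano and Calabi--Yau varieties. arXiv:2203.04823.
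\bibitem[FS86]{FS86} R. Friedman, R. Smith. Degenerations of Prym varieties and intersections of three quadrics. Invent. Math. 85 (1986), 615--635.
\bibitem[Gr04]{Gr04} M. Grinenko. Mori structures on a Fano threefold of index 2 and degree 1. Proc. Steklov Inst. Math. 246 (2004), 103--128.
\bibitem[Isk79]{Isk79} V. Iskovskikh. Birational automorphisms of three-dimensional algebraic varieties. J. Soviet Math. 13 (1980), 815--868.
\bibitem[IM71]{IM71} V. Iskovskikh, Yu. Manin. Three-dimensional quartics and counterexamples to the L\"uroth problem. Mat. Sb. 86 (1971), 140--166.
\bibitem[IP96]{IP96} V. Iskovskikh, A. Pukhlikov. Birational automorphisms of multidimensional algebraic manifolds. J. Math. Sci. 82 (1996), 3528--3613.
\bibitem[Kk01]{Kk01} M. Kawakita. Divisorial contractions in dimension three which contract divisors to smooth points. Invent. Math. 145 (2001), 105--119.
\bibitem[Ka88]{Ka88} Y. Kawamata. Crepant blowing-up of 3-dimensional canonical singularities and its application to degenerations of surfaces. Ann. of Math. 127 (1988), 93--163.
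\bibitem[Ku24]{Ku24} A. Kuznetsov. Quadric bundles and hyperbolic equivalence. Geom. Topol. 28 (2024).
\bibitem[MZ88]{MZ88} M. Miyanishi, D.-Q. Zhang. Gorenstein log del Pezzo surfaces of rank one. J. Algebra 118 (1988), 63--84.
\bibitem[Mo85]{Mo85} S. Mori. On 3-dimensional terminal singularities. Nagoya Math. J. 98 (1985), 43--66.
\bibitem[MP08]{MP08} S. Mori, Yu. Prokhorov. On $\Q$-conic bundles. Publ. RIMS 44 (2008), 315--369.
\bibitem[NS95]{NS95} Y. Namikawa, J. Steenbrink. Global smoothing of Calabi--Yau threefolds. Invent. Math. 122 (1995), 403--419.
\bibitem[Re87]{Re87} M. Reid. Young person's guide to canonical singularities. Proc. Sympos. Pure Math. 46 (1987), 345--414.
\bibitem[Sa16]{Sa16} T. Sano. On deformations of $\Q$-Fano threefolds. arXiv:1203.6323.
\bibitem[Sar80]{Sar80} V. Sarkisov. Birational automorphisms of conic bundles. Math. USSR Izv. 17 (1981), 177--202.
\bibitem[St85]{St85} J. Steenbrink. Vanishing theorems on singular spaces. Ast\'erisque 130 (1985), 330--341.
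\bibitem[St97]{St97} J. Steenbrink. Du Bois invariants of isolated complete intersection singularities. Ann. Inst. Fourier 47 (1997), 1367--1377.
\end{thebibliography}
\end{document}
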